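\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{exm}[equation]{Example}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\frakP}{\mathfrak P}
\newcommand{\defi}[1]{\emph{\textsf{#1}}}

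\begin{document}

\title[Zeta functions of degenerate threefolds]{Zeta functions of maximally degenerate Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for Calabi--Yau threefolds of Serre's isogeny theorem for elliptic curves with nonintegral $j$-invariant. If $\psi$ is an algebraic number that is not integral over $\Z[1/690]$, then no other mirror quintic has the same zeta function as the one with parameter $\psi$, over any number field. More generally, take two pencils with nonconstant Yukawa couplings. If a single pair of fibers, maximally degenerate at a large prime, have the same $L$-function, then the two Picard--Fuchs equations are algebraically equivalent. As an application, we prove the Tate conjecture for all products of mirror quintics with parameters as above.
\end{abstract}

\maketitle

\section{Introduction}

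\subsection{Motivation}

Two elliptic curves over a number field that have the same $L$-function are isogenous. Faltings \cite{Faltings} proved this in 1983. Fifteen years earlier, Serre \cite[Chapter IV]{Serre} had proved it when the $j$-invariant is not an algebraic integer, by studying the $p$-adic Tate module at a single place of multiplicative reduction.

Much less is known for Calabi--Yau threefolds, whose motives do not in general come from abelian varieties. The basic example is the Dwork pencil
\begin{equation} \label{eqn:dwork}
X_\psi : x_0^5+x_1^5+x_2^5+x_3^5+x_4^5-5\psi x_0x_1x_2x_3x_4=0, \qquad \psi^5 \neq 1.
\end{equation}
The diagonal matrices of determinant $1$ with entries in $\mu_5$ act on $X_\psi$ through a group $\Gamma$ of order $125$. The \defi{mirror quintic} $\check X_\psi$ is a projective crepant resolution of $X_\psi/\Gamma$. Its middle cohomology $V_\psi=H^3(X_\psi)^\Gamma$ has rank $4$, and over $\overline{\Q}$ it depends only on $\psi^5$.

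When do $V_\psi$ and $V_{\psi'}$ have the same $L$-function over some number field? The Tate conjecture \cite{Tate} predicts that every such coincidence is explained by an algebraic cycle on $\check X_\psi \times \check X_{\psi'}$. The Zilber--Pink conjecture for variations of Hodge structure \cite{BKU} then predicts that there are very few with $\psi^5 \neq \psi'^5$.

On the Hodge-theoretic side, Usui \cite{Usui} proved a generic Torelli theorem for the mirror quintic. On the arithmetic side, the open image theorem of Cadoret--Tamagawa \cite{CT} bounds the coincidences when $\psi$ is fixed and $\psi'$ has bounded degree: there are finitely many. Lawrence--Venkatesh \cite{LV} introduced a way to prove finiteness statements over a fixed number field with $p$-adic period maps. These results neither identify the exceptions nor apply to all algebraic parameters at once.

In this paper, we answer the question in the setting of Serre's theorem, away from four primes. There is no restriction on the degree or the ramification of the field, and there are no exceptional pairs.

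\subsection{Main theorem}

A \defi{degenerating pencil} over a number field $F$ consists of a smooth curve $C$, a point $0 \in C(F)$ with local parameter $t$, a projective morphism $f\colon X \to C$ of relative dimension $3$, and a finite group $\Gamma$ acting on $X$ over $C$, such that:
\begin{itemize}
\item $f$ is smooth away from $0$ and semistable at $0$;
\item $V=(R^3f_*\Q)^\Gamma$ has Hodge numbers $(1,1,1,1)$; and
\item the monodromy of $V$ around $0$ is a single unipotent Jordan block.
\end{itemize}
By semistable reduction, any one-parameter family of Calabi--Yau threefolds with $h^{2,1}=1$ and a point of maximally unipotent monodromy gives an example after a finite base change.

The Picard--Fuchs equation of $V$ determines a \defi{mirror coordinate} $Q \in t+t^2F[[t]]$ and a \defi{Yukawa coupling}
\[ Y(Q)=1+\sum_{m \geq 1} A_mQ^m \in F[[Q]], \]
whose definitions we recall in section \ref{sec:yukawa}. If $Y \neq 1$, the \defi{order} of $Y$ is the least $d$ with $A_d \neq 0$. For a point $P \neq 0$ of $C$, we write $V_{P,\ell}$ for the $\ell$-adic Galois representation at $P$.

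\begin{thm} \label{thm:main}
Consider two degenerating pencils over $F$ whose Yukawa couplings $Y,Y'$ are nonconstant, of orders $d,d'$. Then there is a finite set $S$ of primes with the following property.

Let $P \in C(\overline F)$ and $P' \in C'(\overline F)$ be points different from $0$ that both reduce to $0$ at a place $\frakP$ above a prime $p \notin S$. Suppose that $V_{P,p}$ and $V'_{P',p}$ are isomorphic on an open subgroup of the inertia group at $\frakP$. Then there is $\gamma \in \overline F^\times$ such that
\begin{equation} \label{eqn:sameyukawa}
Y'(\gamma z^{d})=Y(z^{d'}) \quad \text{in } \overline F[[z]],
\end{equation}
and $(Q(P),Q'(P'))=(z_0^{d'},\gamma z_0^{d})$ for some $z_0$ in the $\frakP$-adic open unit disc.
\end{thm}

So one fiber determines the whole Yukawa coupling, and hence all the instanton numbers, up to a change of scale. The hypothesis $Y \neq 1$ is needed. It excludes symmetric cubes of elliptic pencils, where isogenies give coincidences along infinitely many curves.

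For the Dwork pencil we can name the set $S$.

\begin{thm} \label{thm:quintic}
Let $\psi,\psi' \in \overline{\Q}$ satisfy $\psi^5,\psi'^5 \neq 1$. Suppose that $\psi$ is nonintegral at some place not dividing $690=2\cdot3\cdot5\cdot23$. Then the following are equivalent.
\begin{enumerate}
\item[(a)] $\psi^5=\psi'^5$.
\item[(b)] Over some number field, $X_\psi$ and $X_{\psi'}$ have the same zeta function at almost all places.
\item[(c)] Over some number field, $V_\psi$ and $V_{\psi'}$ have the same Euler factor at almost all places.
\end{enumerate}
\end{thm}

The proof takes place in the residue disc of the point $0$. As in the work of Lawrence--Venkatesh, we read the local Galois representation from the Frobenius structure on the Picard--Fuchs equation. In this disc the monodromy operator fixes any isomorphism up to a scalar, and we obtain four explicit equations between the two parameters. Three of them involve series that behave like polylogarithms of weights $1$, $2$ and $3$. We show that their Newton polygons break at incompatible radii.

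Several ingredients are known. Canonical coordinates on ordinary crystals are due to Deligne \cite{Deligne}. The congruences for the Yukawa coupling in Proposition \ref{prop:frob} are those of Stienstra \cite{Stienstra}, Kontsevich--Schwarz--Vologodsky \cite{KSV,Vologodsky} and Beukers--Vlasenko \cite{BV}; we prove the version we need. Coleman \cite{Coleman} used Newton polygons of Frobenius expansions to control the ramified zeros of $p$-adic integrals. Places of maximally unipotent reduction in the Dwork pencil were used by Harris--Shepherd-Barron--Taylor \cite{HSBT}. What is new here is the solution of the four equations, in sections \ref{sec:single} and \ref{sec:main}.

\subsection{Implications}

The identity \eqref{eqn:sameyukawa} has a global meaning.

\begin{cor} \label{cor:PF}
Take two pencils as in Theorem \textup{\ref{thm:main}}. There is a finite, possibly empty, set of irreducible curves $Z \subset C \times C'$ with the following properties.
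\begin{enumerate}
\item[(a)] The pullbacks of the two Picard--Fuchs connections to a dense open subset of $Z$ are isomorphic up to a quadratic twist.
\item[(b)] Suppose $P$ and $P'$ reduce to $0$ at a common place outside $S$, and $V_P$ and $V'_{P'}$ have the same Euler factors at almost all places of some number field. Then $(P,P')$ lies on one of the curves $Z$.
\end{enumerate}
\end{cor}

We also obtain the Tate conjecture for an explicit class of varieties of unbounded dimension.

\begin{cor} \label{cor:tate}
Let $\psi_1,\dots,\psi_n \in \overline{\Q}$ be numbers, not necessarily distinct, none of which is integral over $\Z[1/690]$. For every prime $\ell$, and over every number field of definition, the $\ell$-adic cohomology of $\check X_{\psi_1} \times \dots \times \check X_{\psi_n}$ is semisimple and the Tate conjecture holds in every codimension.
\end{cor}

Like Serre's theorem, these results need a place of degenerate reduction. We prove nothing when both $\psi$ and $\psi'$ are integral over $\Z[1/690]$.

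\subsection{Plan of paper}

In section \ref{sec:setup}, we describe the Galois representation of a degenerate fiber and derive the four equations. In section \ref{sec:single}, we solve them for two fibers of one pencil. In section \ref{sec:main}, we treat two pencils and prove Theorem \ref{thm:main} and Corollary \ref{cor:PF}. Section \ref{sec:quintic} is devoted to quintic threefolds.

\section{Cohomological Setup} \label{sec:setup}

Throughout, $W=W(\overline{\F}_p)$ has Frobenius $\sigma$ and fraction field $K_0$. We write $\ord$ for the valuation on $\overline K_0$ with $\ord p=1$. In this section we fix a degenerating pencil.

\subsection{The Yukawa coupling} \label{sec:yukawa}

Let $H$ be the $\Gamma$-invariant part of the relative logarithmic de Rham cohomology of $f$ in degree $3$. It carries the Gauss--Manin connection $\nabla$, the Hodge filtration, and an alternating pairing. Let $\delta=t\,d/dt$ act through $\nabla$, and let $N$ be the operator it induces on the fiber $H_0$.

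We have $N^3 \neq 0$, and $N$ has type $(-1,-1)$ on the limit mixed Hodge structure \cite{Steenbrink}. So if $\omega$ generates $\Fil^3$ near $0$, then the sections $f_i=\delta^{3-i}\omega$, for $0 \leq i \leq 3$, form a basis there. The sections $f_i,\dots,f_3$ span $\Fil^i$, and $\langle \omega,\delta^3\omega\rangle$ does not vanish at $0$.

Over $F[[t]]$, the subspace $\ker N^{i+1} \subseteq H_0$ extends uniquely to a $\nabla$-stable direct summand $U_i$, which is complementary to $\Fil^{i+1}$. Let $e_i$ be the generator of $\Fil^i \cap\, U_i$ that is horizontal modulo $U_{i-1}$ and satisfies $e_i(0)=f_i(0)$. By Griffiths transversality,
\[ \nabla e_0=0, \qquad \nabla e_i=\eta_ie_{i-1} \quad (i=1,2,3), \]
where $\eta_i \in (1+tF[[t]])\,dt/t$. The pairing $\langle e_i,e_j\rangle$ vanishes unless $i+j=3$, and then it is constant. Differentiating $\langle e_3,e_1\rangle=0$ gives $\langle e_3,e_0\rangle=\langle e_1,e_2\rangle$ and $\eta_1=\eta_3$.

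Define $Q \in t+t^2F[[t]]$ by $dQ/Q=\eta_1$, and put $Y=\eta_2/\eta_1$. With $\theta=Q\,d/dQ$, we have
\begin{equation} \label{eqn:normalform}
\theta e_3=e_2, \qquad \theta e_2=Ye_1, \qquad \theta e_1=e_0, \qquad \theta e_0=0.
\end{equation}
Let $L_j$ be the series without constant term such that $\theta^jL_j=Y-1$. Let $v_0,\dots,v_3$ be the unique basis with $v_i(0)=e_i(0)$ and $\theta v_i=v_{i-1}$, where $v_{-1}=0$. Then
\begin{equation} \label{eqn:periods}
e_0=v_0, \quad e_1=v_1, \quad e_2=v_2+L_1v_1-L_2v_0, \quad e_3=v_3+L_2v_1-2L_3v_0.
\end{equation}
Indeed, the right-hand sides satisfy \eqref{eqn:normalform} and have the correct values at $0$.

\subsection{Frobenius structure}

From now on we suppose that $Y$ is nonconstant, of order $d$.

\begin{defn} \label{def:good}
An embedding $F \hookrightarrow K_0$ is \defi{good} if:
\begin{enumerate}
\item[(i)] $p \nmid 6d\,\#\Gamma$ and $A_d \in W^\times$;
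\item[(ii)] $C$ extends to a smooth curve over $W$ on which $t$ is a local equation for the section $0$, and near this section $f$ extends to a proper $\Gamma$-equivariant morphism that is \'etale locally given by $z_1\cdots z_r=t$;
\item[(iii)] $\omega$ extends to a relative logarithmic $3$-form on this model, and $\langle \omega,\delta^3\omega\rangle \in W[[t]]^\times$.
\end{enumerate}
\end{defn}

By spreading out, for all but finitely many $p$ every place of $F$ above $p$ arises from a good embedding. Fix one, and put $R=W[[t]]$.

Let $M \subset H \otimes R[1/p]$ be the image of the invariant logarithmic de Rham cohomology of the model. It contains the $f_i$, and the pairing is $R$-valued on it. The Gram matrix of the $f_i$ is invertible by (iii), so they form a basis of $M$.

Let $\phi$ be a $\sigma$-linear endomorphism of $R$ with $\phi(t) \in t^p(1+pR)$. Logarithmic crystalline cohomology \cite[\S\S2--3]{HK}, \cite[\S 2.1]{Tsuji} provides a horizontal $\phi$-linear map $\Phi\colon M \to M$ with
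\begin{equation} \label{eqn:crystal}
\Phi(f_i) \in p^iM, \qquad \langle \Phi a,\Phi b\rangle=p^3\phi\langle a,b\rangle.
\end{equation}
The divisibility uses $p>3$. The induced map $\Phi_0$ on $M/tM$ satisfies $N\Phi_0=p\Phi_0N$.

\begin{prop} \label{prop:frob}
There is $c \in 1+pW$ such that $q=cQ$ is a coordinate on $R$ and the following hold for the lift $\phi(q)=q^p$, once $\omega$ is rescaled by an element of $W^\times$.
\begin{enumerate}
\item[(a)] The series $Y$ and $L_3-p^{-3}\phi(L_3)$ lie in $W[[q]]$.
\item[(b)] There is $\kappa \in p^3W$ such that the vectors
\[ b_i=e_i(0) \quad (i \leq 2), \qquad b_3=e_3(0)+2\kappa e_0(0) \]
satisfy $\Phi_0b_i=p^ib_i$ and $Nb_i=b_{i-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $\phi(t)=t^p$. We have
\begin{equation} \label{eqn:phizero}
\Phi_0e_i(0)=p^{i-3}N^{3-i}\Phi_0e_3(0).
\end{equation}
So $\Phi_0$ is triangular with diagonal entries $p^i\epsilon$ for some $\epsilon \in W$, which is a unit by \eqref{eqn:crystal}. The residue field is algebraically closed, so we may rescale $\omega$ to make $\epsilon=1$.

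We first show that the $e_i$ form a basis of $M$. By \eqref{eqn:crystal}, the operator $\Psi=p^{-i(i+1)/2}\bigwedge^{i+1}\Phi$ preserves $\bigwedge^{i+1}M$. The vector $\xi=e_0\wedge\dots\wedge e_i$ is horizontal, and $\Psi\xi$ is horizontal with the same value at $0$. Hence $\Psi\xi=\xi$. It follows that $\Psi^n(f_0\wedge\dots\wedge f_i)$ converges $t$-adically to $\xi$, so $\xi \in \bigwedge^{i+1}M$. Write $e_i=\sum_{j \geq i}\alpha_{ij}f_j$, with $\alpha_{ii}(0)=1$. The products $\alpha_{00}\cdots\alpha_{i-1,i-1}\alpha_{ij}$ are among the coordinates of $\xi$. By induction on $i$, all the $\alpha_{ij}$ lie in $R$.

For every lift $\phi$ we can therefore write
\[ \Phi e_i=p^i\Bigl(e_i+\sum_{j<i}m_{ij}e_j\Bigr), \qquad m_{ij} \in R. \]
Horizontality gives $dm_{10}=p^{-1}\phi^*\eta_1-\eta_1$. For $\phi(t)=t^p$ this shows that $\phi(Q)/Q^p \in 1+ptR$. So $Q \in R$ by the Dieudonn\'e--Dwork lemma, and then $Y \in R$ by \eqref{eqn:normalform}.

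Now let $c \in 1+pW$, put $q=cQ$, and pass to the lift $\phi(q)=q^p$. By the Taylor formula for a change of lift, this adds $p^{-1}\log(c^p/\sigma c)$ to $m_{10}(0)$. Since $p-\sigma$ is bijective on $pW$, we can choose $c$ so that $m_{10}(0)=0$. Then $m_{10}=0$.

By \eqref{eqn:phizero}, $m_{ij}(0)$ depends only on $i-j$. The relation $\langle\Phi e_3,\Phi e_2\rangle=0$ gives $m_{31}(0)+m_{20}(0)=0$. So all the $m_{ij}(0)$ vanish, except perhaps $\mu=m_{30}(0)$. Applying $\theta\Phi=p\Phi\theta$ to $e_2$ and $e_3$, we find $m_{32}=0$ and
\[ \theta m_{21}=\phi(Y)-Y, \quad \theta m_{20}=-m_{21}, \quad \theta m_{31}=m_{21}, \quad \theta m_{30}=m_{20}-m_{31}. \]
Integrating gives $m_{30}=\mu+2(L_3-p^{-3}\phi(L_3))$, which proves (a). For (b), take $\kappa \in W$ to be the solution of $\sigma\kappa=p^3(\kappa-\mu/2)$.
\end{proof}

In local arguments we regard $Y$ and the $L_j$ as series in $q$. They converge on the open unit disc.

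\subsection{Degenerate fibers}

Let $K/K_0$ be a finite extension with uniformizer $\pi$, and take the branch of the logarithm with $\log\pi=0$. Let $P \in C(K)$ be a point different from $0$ that reduces to $0$, and put $x=q(P)$.

\begin{prop} \label{prop:Dst}
The representation $V_{P,p}$ of $\Gal(\overline K/K)$ is semistable. Its filtered module is $H_0\otimes K_0$, with Frobenius $\Phi_0$ and with monodromy operator $\ord(x)N$, up to a normalizing factor that depends only on $K$. The step $\Fil^i$ is spanned by the first $4-i$ of the vectors
\[ g\bigl(b_3+L_2(x)b_1-2(L_3(x)+\kappa)b_0\bigr), \quad g\bigl(b_2+L_1(x)b_1-L_2(x)b_0\bigr), \quad gb_1, \quad gb_0, \]
where $g=\exp(\log(x)N)$.
\end{prop}

\begin{proof}
The fiber at $P$ has a proper model that is \'etale locally given by $z_1\cdots z_r=t(P)$. For such models, the semistable comparison theorem \cite{Tsuji}, \cite[Theorem 9.5]{CK} identifies the filtered module of \'etale cohomology with the Hyodo--Kato cohomology of the special fiber, filtered through the Hyodo--Kato isomorphism. We recall how to compute the latter \cite[\S 5]{HK}.

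Write $x=h(\pi)$, where $h(T)=T^e\epsilon(T) \in W[[T]]$ and $\epsilon(0)$ is a Teichm\"uller unit. Consider the divided power envelope of the map $W[T] \to \mathcal O_K$ sending $T$ to $\pi$. By base change, the invariant logarithmic crystalline cohomology of the model over this envelope is, after inverting $p$, the pullback of $M$ along $q \mapsto h(T)$. Its fiber at $T=0$ is $(H_0\otimes K_0,\Phi_0,eN)$.

The Hyodo--Kato isomorphism is the value at $T=\pi$ of the unique Frobenius-equivariant section of this fiber. That is also the unique section on which $T\,d/dT$ acts by $eN$. It sends $e_i(0)$ to $\sum_{n}(-\log\epsilon(T))^nv_{i-n}/n!$. Since $\log\epsilon(\pi)=\log x$, the vector $v_i(P)$ corresponds to $ge_i(0)$. Now use \eqref{eqn:periods}.
\end{proof}

Take a second pencil, which may be the same one, and mark its data with primes. Suppose that the embedding is good for both.

\begin{cor} \label{cor:equations}
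Suppose $V_{P,p} \simeq V'_{P',p}$ over $K$. Put $x=q(P)$, $y=q'(P')$, and $\lambda=\ord y/\ord x$. Then
\begin{equation} \label{eqn:system}
\begin{aligned}
\log y&=\lambda\log x, & L_1'(y)&=\lambda L_1(x), \\
L_2'(y)&=\lambda^2L_2(x), & \qquad L_3'(y)+\kappa'&=\lambda^3(L_3(x)+\kappa).
\end{aligned}
\end{equation}
\end{cor}

\begin{proof}
Let $\iota$ be the isomorphism of filtered modules. It commutes with Frobenius, so $\iota b_i \in \Q_p^\times b_i'$. We scale it so that $\iota b_3=b_3'$. It commutes with monodromy, so $\iota N=\lambda N'\iota$, and hence $\iota b_i=\lambda^{3-i}b_i'$.

Thus $\iota$ carries each vector listed in Proposition \ref{prop:Dst} to its counterpart. In the first vector, the coefficient of $b_2'$ gives $\log y=\lambda\log x$. We can then cancel $g'$ from the first two vectors and read off the other three equations.
\end{proof}

\section{Two Fibers of One Pencil} \label{sec:single}

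We now study the system \eqref{eqn:system}. This section contains the steps common to all cases, and it solves the system in the case needed for the Dwork pencil. Throughout, $p \geq 5$, and $x,y \in \overline K_0^\times$ have positive valuation.

\subsection{Basic properties}

A series $Y=1+\sum_{m \geq d}a_mq^m \in W[[q]]$ is \defi{admissible of order $d$} if $p \nmid d$, $a_d \in W^\times$, and
\[ c_m=\frac{a_m-\sigma(a_{m/p})}{m^3} \in W \quad \text{for all } m \geq 1. \]
Here $a_{m/p}=0$ when $p \nmid m$. Proposition \ref{prop:frob}(a) says that the Yukawa coupling is admissible. Note that $c_m=0$ for $m<d$, and that $c_d$ is a unit. By telescoping,
\begin{equation} \label{eqn:expansion}
L_j(x)=\sum_{i \geq 0}p^{-ji}\sum_{m \geq d}m^{3-j}\sigma^i(c_m)x^{mp^i}.
\end{equation}
In a sum of this shape, we call the coefficient of $p^{-ji}$ the \defi{$i$th block}. In \eqref{eqn:expansion} it has valuation $dp^i\ord x$, for each $j \in \{1,2,3\}$.

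Suppose that the blocks of such a sum have positive valuations $M_i$ that do not depend on $j$, and that the sum vanishes for $j=1$ and for $j=2$. Then $M_i-i$ is minimal at two indices $i_0<i_1$, and $M_i-2i$ is minimal at two indices $i_2<i_3$. Comparing the values at $i_0$, $i_1$ and $i_2$, we find
\begin{equation} \label{eqn:indices}
i_1 \leq i_2, \qquad M_{i_2} \geq M_{i_1}>1, \qquad M_{i_2}-M_{i_1} \leq 2(i_2-i_1).
\end{equation}

\begin{lem} \label{lem:twoslopes}
Suppose that the nonzero blocks are indexed by a nonempty interval of integers, and that their valuations $M_i>0$ satisfy $M_{i+1} \geq pM_i$. Then the sum does not vanish for both $j=1$ and $j=2$. In particular, $L_1(x)$ and $L_2(x)$ are not both zero.
\end{lem}

\begin{proof}
Otherwise, with $n=i_3-i_2$, we would have $2n=M_{i_3}-M_{i_2} \geq (p^n-1)M_{i_2}>2n$.
\end{proof}

The next lemma says that a nonconstant Yukawa coupling determines its own canonical coordinate. It is a local counterpart of Dwork's theorem on the uniqueness of Frobenius structures \cite{Dwork}.

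\begin{lem} \label{lem:unique}
Let $u \in W^\times$. If $Y(q)$ and $Y(uq)$ are both admissible, then $u$ is a root of unity.
\end{lem}

\begin{proof}
For $k \geq 1$ we have $a_{dp^k} \equiv \sigma(a_{dp^{k-1}}) \pmod{p^{3k}}$, so all these coefficients are units. The same congruence for $Y(uq)$ then gives $(u^p/\sigma u)^{dp^{k-1}} \equiv 1 \pmod{p^{3k}}$. Since $u^p/\sigma u \in 1+pW$, we get $u^p/\sigma u \equiv 1 \pmod{p^{2k+1}}$ for every $k$. So $\sigma u=u^p$.
\end{proof}

\subsection{The scaling factor}

Let $Y$ and $Y'$ be admissible of the same order $d$, let $\kappa,\kappa' \in p^3W$, and suppose that $(x,y)$ solves \eqref{eqn:system}. Exchanging the two sides if necessary, we assume that $a=\ord\lambda \geq 0$.

\begin{prop} \label{prop:scaling}
We have $\lambda=p^a$, and $y=\zeta x^{p^a}$ for a root of unity $\zeta$.
\end{prop}

\begin{proof}
Write $\lambda=p^a\lambda_0$, and suppose $\lambda_0 \neq 1$. Expand $\lambda^{-j}L_j'(y)-L_j(x)$ by \eqref{eqn:expansion}. The second term contributes to the $i$th block an element of valuation $dp^i\ord x$. For $i \geq a$, the first term contributes an element of valuation $\lambda_0dp^i\ord x$. These valuations differ, so
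\[ M_i=\begin{cases} dp^i\ord x & \text{if } i<a, \\ \min(1,\lambda_0)\,dp^i\ord x & \text{if } i \geq a. \end{cases} \]

Take indices $i_0,\dots,i_3$ as in \eqref{eqn:indices}. If $i_2$ and $i_3$ were in the same one of these two ranges, the proof of Lemma \ref{lem:twoslopes} would give a contradiction. So $i_2<a \leq i_3$. The same estimate and the last inequality of \eqref{eqn:indices} give $i_2=i_1$. By strict convexity in the first range, $i_1=i_0+1$. Therefore, with $n=i_3-i_1 \geq 1$,
\[ M_{i_0}=\frac{1}{p-1}, \qquad M_{i_3}=\frac{p}{p-1}+2n. \]
So $M_{i_3}/M_{i_0}=p+2n(p-1)$. This ratio also equals $\min(1,\lambda_0)p^{n+1}$, and $\lambda_0$ is a $p$-adic unit. Hence $p^{n+1}$ divides $p+2n(p-1)$, which is a smaller positive integer. This is a contradiction, so $\lambda_0=1$.

Finally, $y/x^{p^a}$ is a unit whose logarithm vanishes.
\end{proof}

Write $\zeta=\zeta_0\zeta_1$, where $\zeta_0 \in W$ has order prime to $p$ and $\zeta_1$ has order $p^n$. Put
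\begin{equation} \label{eqn:Delta}
\Delta_j=p^{-ja}L_j'(y)-L_j(x)=\sum_{i \geq 0}p^{-ji}\sum_{m \geq d}m^{3-j}C_{i,m}x^{mp^i}.
\end{equation}
The coefficients are integral, and they are given by
\[ C_{i,m}=\begin{cases} -\sigma^i(c_m) & \text{if } i<a, \\ \sigma^{i-a}(c_m')\zeta^{mp^{i-a}}-\sigma^i(c_m) & \text{if } i \geq a. \end{cases} \]
The remaining equations of \eqref{eqn:system} become
\begin{equation} \label{eqn:remaining}
\Delta_1=\Delta_2=0, \qquad \Delta_3=\kappa-p^{-3a}\kappa'.
\end{equation}

\begin{lem} \label{lem:leading}
We have $a_d'\zeta_0^d \equiv \sigma^a(a_d) \pmod p$.
\end{lem}

\begin{proof}
Otherwise every $C_{i,d}$ is a unit. The $i$th block then has valuation $dp^i\ord x$, which contradicts Lemma \ref{lem:twoslopes}.
\end{proof}

\subsection{Proportional Yukawa couplings}

We write $\sigma^aY$ for the series with coefficients $\sigma^a(a_m)$.

\begin{prop} \label{prop:proportional}
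If $Y'(\zeta_0q)=(\sigma^aY)(q)$, then $a=0$ and $y=\zeta_0x$.
\end{prop}

\begin{proof}
Since $\sigma\zeta_0=\zeta_0^p$, the hypothesis gives $c_m'\zeta_0^m=\sigma^a(c_m)$ for all $m$. So for $i \geq a$,
\[ C_{i,m}=\sigma^i(c_m)\bigl(\zeta_1^{mp^{i-a}}-1\bigr). \]
The blocks with $i \geq a+n$ vanish. In each of the others the term $m=d$ dominates, and $M_i=\epsilon_i+dp^i\ord x$. Here $\epsilon_i=0$ for $i<a$, and
\begin{equation} \label{eqn:epsilon}
\epsilon_i=\frac{1}{(p-1)p^{a+n-1-i}} \qquad \text{for } a \leq i<a+n.
\end{equation}
Thus $M_{i+1} \geq pM_i$ throughout. By Lemma \ref{lem:twoslopes} there can be no nonzero blocks, so $a=n=0$.
\end{proof}

\begin{cor} \label{cor:single}
Consider a pencil whose Yukawa coupling has order $d$ and lies in $\Q[[Q^d]]$, together with a good embedding. If $P$ and $P'$ reduce to $0$ and $V_{P,p} \simeq V_{P',p}$ over a finite extension of $K_0$, then $Q(P)^d=Q(P')^d$.
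\end{cor}

\begin{proof}
Here $a_m=A_mc^{-m}$, so $(\sigma Y)(q)=Y(uq)$ with $u=c/\sigma c \in 1+pW$. Lemma \ref{lem:unique} gives $u=1$, that is, $\sigma Y=Y$. Apply Corollary \ref{cor:equations} and Proposition \ref{prop:scaling} with $Y'=Y$. By Lemma \ref{lem:leading} we have $\zeta_0^d=1$, so Proposition \ref{prop:proportional} applies.
\end{proof}

\section{Proof of the main result} \label{sec:main}

\subsection{Yukawa couplings that differ}

When the two series agree only to finite order, two terms of a block may cancel. We rule this out with the equation of weight $3$. We keep the notation of \eqref{eqn:Delta}.

\begin{prop} \label{prop:differ}
Let $w \geq d$ be an integer with $p>4w$, and let $u \in W$ satisfy $u \equiv \zeta_0 \pmod p$. Suppose that
\[ a_m'u^m=\sigma^a(a_m) \quad \text{for } m<w, \qquad a_w'u^w \not\equiv \sigma^a(a_w) \pmod p. \]
Then \eqref{eqn:remaining} does not hold.
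\end{prop}

\begin{proof}
Suppose that it holds. By Lemma \ref{lem:leading}, $w>d$.

Put $s=\ord(u-\zeta_0)$, which is a positive integer or $\infty$. Let $\epsilon_i=0$ for $i<a$, and let $\epsilon_i=\ord(\zeta^{p^{i-a}}-\sigma^{i-a}u)$ for $i \geq a$. Then $\epsilon_i$ is given by \eqref{eqn:epsilon} for $a \leq i<a+n$, and it equals $s$ for $i \geq a+n$. For $i \geq a$ and $m<w$ we have
\[ m^3C_{i,m}=\sigma^{i-a}(a_m')\bigl(\zeta^{mp^{i-a}}-\sigma^{i-a}(u)^m\bigr). \]
So for $i \geq a$ we have $\ord C_{i,d}=\epsilon_i$, $\ord C_{i,m} \geq \epsilon_i$ for $m<w$, and $\ord C_{i,w}=0$. Put
\[ r_i=p^i\ord x, \qquad M_i=\min(\epsilon_i+dr_i,\ wr_i). \]

Call $i$ \defi{balanced} if the two entries of this minimum are equal, that is, if $\epsilon_i=(w-d)r_i$. An index $i<a$ is never balanced. If $i$ is not balanced, the $i$th block has valuation exactly $M_i$. If $i$ is balanced, the terms $m=d$ and $m=w$ have valuation $M_i$, and all the others have larger valuation. We say that $i$ \defi{cancels for $j$} if the $i$th block of $\Delta_j$ has valuation greater than $M_i$. Only balanced indices can cancel. Since $d \not\equiv w \pmod p$, no index cancels for two consecutive values of $j$.

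From $dr_i \leq M_i \leq wr_i$ we get $M_{i+1}>4M_i$. So the differences $D_i=M_{i+1}-M_i$ satisfy
\[ D_i>3M_i, \qquad D_{i+1}>3D_i. \]
If no $D_i$ equals $j$, then $M_i-ji$ has a unique minimizer, namely the least $i$ with $D_i>j$. For $j=1,2$ this index must cancel for $j$, because $\Delta_j=0$.

If no $D_i$ were in $[1,2]$, the same index would cancel for $j=1$ and for $j=2$. So there is $k$ with $1 \leq D_k \leq 2$. Then $1<M_{k+1}<3$ and $D_{k+1}>3$, and $D_i<1$ for $i<k$. Since $D_k$ cannot equal both $1$ and $2$, at least one of $k$ and $k+1$ cancels. In particular $a \leq k+1$.

For $j=3$ the unique minimizer is $k+1$. As $\kappa,\kappa' \in p^3W$, we have
\[ \ord\Delta_3 \geq 3-3a \geq -3k>M_{k+1}-3(k+1). \]
So $k+1$ cancels for $j=3$, and hence not for $j=2$. This forces $D_k=2$, and then $k$ cancels for $j=1$. Both $k$ and $k+1$ are therefore balanced, and
\[ p\epsilon_k=\epsilon_{k+1}=(1-d/w)M_{k+1}>\frac1w>\frac1{p-1}. \]
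By \eqref{eqn:epsilon}, this is possible only if $\epsilon_{k+1}=s$, a positive integer. But $\epsilon_k=s/p$ is then neither equal to $s$ nor of the form \eqref{eqn:epsilon}. This is a contradiction.
\end{proof}

\subsection{Proof of main theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
We may assume that $F/\Q$ is Galois. Put into $S$ the primes that ramify in $F$, and those with an embedding that is not good for one of the pencils. For $p \notin S$, Corollary \ref{cor:equations} gives a solution of \eqref{eqn:system}.

We first make the two orders equal. For $p \nmid r$, replace the data $(Y(q),x,\kappa,c)$ by $(Y(q^r),x^{1/r},r^{-3}\kappa,c^{1/r})$. This preserves admissibility, and it does not change the ratios
\[ \frac{\log x}{\ord x}, \quad \frac{L_1(x)}{\ord x}, \quad \frac{L_2(x)}{(\ord x)^2}, \quad \frac{L_3(x)+\kappa}{(\ord x)^3}. \]
So it preserves \eqref{eqn:system}. Take $r=d'$ for the first pencil and $r=d$ for the second. After renaming, both series have the same order $d$. We must find $\beta \in \overline F^\times$ with $Y'(\beta Q)=Y(Q)$ and $y/c'=\beta x/c$. This claim is symmetric in the two pencils, so we may assume $a \geq 0$, provided that we enlarge $S$ below for both orderings.

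For $\tau \in \Gal(F/\Q)$ and $w>d$, consider the equations
\begin{equation} \label{eqn:scheme}
A_m'\beta^m=\tau(A_m) \qquad (m<w)
\end{equation}
in the unknown $\beta$. They define a finite \'etale $F$-scheme $Z_{\tau,w}$, possibly empty. These schemes decrease as $w$ grows. So there is $B \geq d$ such that, for every $\tau$, a point of $Z_{\tau,B+1}$ satisfies the equations for all $m$. Enlarge $S$ so that it contains the primes $p \leq 4B$, and so that \eqref{eqn:scheme} defines a finite \'etale scheme over $\mathcal O_F[1/S]$ for every $\tau$ and every $w$ with $d<w \leq B+1$.

Now let $p \notin S$, and take $a$ and $\zeta$ from Proposition \ref{prop:scaling}. Let $\tau$ be the restriction of $\sigma^a$ to $F$. For $u \in W$ and $\beta=u\sigma^a(c)/c'$, the $m$th equation of \eqref{eqn:scheme} is equivalent to $a_m'u^m=\sigma^a(a_m)$. Note that $\beta \equiv u \pmod p$.

Suppose that $\zeta_0$ fails to satisfy the $m$th equation modulo $p$ for some $m \leq B$, and let $w$ be the least such $m$. Then $w>d$ by Lemma \ref{lem:leading}. By Hensel's lemma, the reduction of $\zeta_0$ lifts to a $W$-point of $Z_{\tau,w}$. This contradicts Proposition \ref{prop:differ}.

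So the reduction of $\zeta_0$ lifts to a $W$-point $\beta$ of $Z_{\tau,B+1}$, and the corresponding $u$ satisfies $Y'(uq)=(\sigma^aY)(q)$. By Lemma \ref{lem:unique}, $u=\zeta_0$. By Proposition \ref{prop:proportional}, $a=0$ and $y=ux$. Hence $\tau=1$, and the algebraic number $\beta$ has the required properties.
\end{proof}

\subsection{Monodromy groups}

To pass from Euler factors to isomorphisms, we need irreducibility.

\begin{prop} \label{prop:big}
Let $E/F$ be a finite extension, and let $P \in C(E)$ be different from $0$. Suppose that $P$ reduces to $0$ at a place $\frakP$ whose restriction to $F$ arises from a good embedding. Then for every $\ell$, the image of $\Gal(\overline E/E)$ on $V_{P,\ell}$ is Zariski dense in $\GSp_4$.
\end{prop}

\begin{proof}
The monodromy operator at $\frakP$ is a single Jordan block. For $\ell=p$ this follows from Proposition \ref{prop:Dst}. For $\ell \neq p$, Abhyankar's lemma shows that inertia acts through an open subgroup of the local monodromy group at $0$.

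Let $\nu$ be the norm of $\frakP$. The Frobenius eigenvalues on the graded pieces of the kernel filtration are $\alpha,\alpha\nu,\alpha\nu^2,\alpha\nu^3$ for some $\alpha$. The pairing gives $\alpha=\pm1$.

Suppose that, after a finite extension of $E$, the representation $V_{P,\ell}\otimes\overline{\Q}_\ell$ has a subrepresentation $U$ of rank $r$ with $0<r<4$. Locally, $U$ must correspond to the kernel of the $r$th power of the monodromy operator. So the character $\chi=(\det U)(r(r-1)/2)$ has finite order on the decomposition group at $\frakP$. On the other hand, $\chi$ is Hodge--Tate, so it comes from an algebraic Hecke character \cite[Chapter III]{Serre}. By purity its weight is $3r-r(r-1)=r(4-r) \neq 0$. At any place where such a character is unramified, including places above $\ell$, its Frobenius value is a Weil number of that weight. After a further finite extension, this is a contradiction.

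So the identity component of the Zariski closure is absolutely irreducible, and its derived group is $\Symp_4$ or $\Sym^3\SL_2$. The rank is independent of $\ell$ \cite{SerreRibet}, and the similitude character has infinite order. It therefore suffices to exclude $\Sym^3\SL_2$ for $\ell=p$.

In that case, the Tannakian formalism gives a form $G$ of $\G_m\cdot\Sym^3\SL_2$ acting on $H_0\otimes K_0$. It contains $\exp(zN)$ for all $z$, and both the slope grading and the Hodge filtration are defined by cocharacters of $G$. The complete flags fixed by Borel subgroups of $G$ form a projective line. The group $\exp(zN)$ acts transitively on the complement of the kernel filtration in this line. Hence the Hodge flag is obtained from the flag of $(b_3,b_2,b_1,b_0)$ by applying some $\exp(zN)$. By Proposition \ref{prop:Dst}, $L_1(x)=L_2(x)=0$. This contradicts Lemma \ref{lem:twoslopes}.
\end{proof}

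\subsection{Picard--Fuchs equations}

\begin{proof}[Proof of Corollary \textup{\ref{cor:PF}}]
Only finitely many $\gamma$ satisfy \eqref{eqn:sameyukawa}, as one sees from the leading coefficients. For each of them, let $\Sigma$ be the formal branch of $C \times C'$ given by $(Q,Q')=(z^{d'},\gamma z^d)$, and let $Z$ be its Zariski closure.

In the situation of (b), the representations $V_{P,p}$ and $V'_{P',p}$ are isomorphic, by the Chebotarev density theorem and Proposition \ref{prop:big}. By Theorem \ref{thm:main}, $(P,P')$ is a $\frakP$-adic point of some branch $\Sigma$, so it lies on $Z$. It remains to show that $Z$ is a curve and satisfies (a).

We work over $\C$, where $\Sigma$ converges because the connections are regular. Each geometric monodromy group is Zariski dense in $\Symp_4$. Indeed, its identity component is semisimple and contains a regular unipotent element, so the only alternative is $\Sym^3\SL_2$. In that case the Hodge flags would lie in one orbit of $\exp(zN)$, as in the last proof, and \eqref{eqn:periods} would give $Y=1$.

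Along $\Sigma$, the bases $(d')^{-i}e_i$ and $d^{-i}e_i'$ satisfy the same differential system, by \eqref{eqn:normalform} and \eqref{eqn:sameyukawa}. So after a suitable identification of solution spaces, the two period maps to the variety of symplectic flags agree along $\Sigma$. Agreement of two flags is an algebraic condition of codimension $4$, while $C \times C'$ has dimension $2$.

The Ax--Schanuel theorem of Bakker--Tsimerman \cite[Theorem 1.1]{BT} concerns the intersection of the graph of a period map with an algebraic variety. It says that a component of larger than expected dimension projects into a proper algebraic subvariety of the base. Hence $Z$ is a curve.

By analytic continuation, the two period maps agree on the universal cover of a dense open subset of $Z$. The lines $\Fil^3$ form a connected family that spans the whole space, so only scalars fix all of them. The two symplectic monodromy representations therefore agree up to sign. Since the connections are regular, this proves (a).
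\end{proof}

\section{Quintic Threefolds} \label{sec:quintic}

\subsection{The Dwork pencil}

Let $F=\Q(\mu_5)$ and $t=1/(5\psi)$. The pencil \eqref{eqn:dwork} becomes
\[ x_0x_1x_2x_3x_4=tG, \qquad G=x_0^5+\dots+x_4^5. \]
Take $\omega=\Res\bigl(\Omega/(x_0\cdots x_4-tG)\bigr)$, where $\Omega$ is the standard form on $\PP^4$. The computation of Candelas--de la Ossa--Green--Parkes \cite{CDGP}, written in this coordinate, gives $Q \in t\,\Q[[t^5]]$ and
\begin{equation} \label{eqn:quinticdata}
\langle\omega,\delta^3\omega\rangle=\frac{\pm5}{1-(5t)^5}, \qquad Y=1+575\,Q^5+975375\,Q^{10}+\cdots \in \Q[[Q^5]].
\end{equation}

\begin{lem} \label{lem:quinticgood}
After blowing up in the fiber over $0$, the Dwork pencil is a degenerating pencil, and every embedding with $p \nmid 690$ is good.
\end{lem}

\begin{proof}
Condition (i) holds because $d=5$, $\#\Gamma=5^3$, and $575=5^2\cdot23$.

Over $\Z[1/5]$, the hypersurface $G=0$ is transverse to all coordinate strata. So near $t=0$ the total space is \'etale locally given by $z_1\cdots z_r=t$ or by $z_1\cdots z_r=tG$, where $G$ is a further coordinate. Blow up in turn the strict transforms of the five $\Gamma$-stable divisors $x_i=t=0$.

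Consider the second local form. The first blow-up has a chart $z_1=tz_1'$, which is smooth over the base. In its other chart, $t=z_1t'$ and $z_2\cdots z_r=t'G$. Repeating the process in this chart, we end with smooth charts in which $t$ is a product of distinct coordinates. This proves (ii).

The blow-ups are small, so $\omega$ remains a section of the relative dualizing sheaf, which is the sheaf of relative logarithmic $3$-forms. Now (iii) follows from \eqref{eqn:quinticdata}.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:quintic}}]
If (a) holds, then rescaling $x_0$ by a fifth root of unity gives a $\Gamma$-equivariant isomorphism $X_\psi \simeq X_{\psi'}$. So (a) implies (b).

Let $\frakP \nmid 690$ be a place at which $\psi$ is nonintegral, and let $p$ be its residue characteristic. By Lemma \ref{lem:quinticgood} and Proposition \ref{prop:big}, $V_{\psi,\ell}$ is irreducible over every number field and for every $\ell$.

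Assume (b). By purity and the Chebotarev density theorem, $V_{\psi,\ell}$ is a constituent of $H^3(X_{\psi'})$. It has a Hodge--Tate weight $0$, and the complement of $V_{\psi',\ell}$ in $H^3(X_{\psi'})$ has none. So it is a constituent of $V_{\psi',\ell}$, which has the same rank. This gives (c).

Assume (c). Then $V_{\psi,\ell} \simeq V_{\psi',\ell}$ for every $\ell$. We claim that $\psi'$ is also nonintegral at $\frakP$. If it is integral, there are two cases.
\begin{itemize}
\item If $\psi'^5 \not\equiv 1 \pmod{\frakP}$, then $X_{\psi'}$ has good reduction.
\item If $\psi'^5 \equiv 1 \pmod{\frakP}$, then for $\ell \neq p$ inertia acts through the local monodromy at a conifold point, which is a transvection \cite[\S1]{HSBT}.
\end{itemize}
In neither case is the monodromy operator a single Jordan block, so the claim holds.

Thus both points reduce to $t=0$. By Corollary \ref{cor:single}, their mirror coordinates differ by a fifth root of unity $\xi$. The series $Q$ is injective on the residue disc and satisfies $Q(\xi t)=\xi Q(t)$. Hence $\psi^5=\psi'^5$.
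\end{proof}

\subsection{Discussion and applications}

\begin{proof}[Proof of Corollary \textup{\ref{cor:tate}}]
Both assertions may be checked over a finite extension of the base field. Suppose that the $\psi_i^5$ take $k$ distinct values, and choose one parameter for each value. Consider the Zariski closure of the Galois image on the sum of the corresponding $V_{\psi_i,\ell}$. Its derived Lie algebra is a subalgebra of $\mathfrak{sp}_4^{\,k}$, and it surjects onto each factor by Proposition \ref{prop:big}.

Suppose that it does not surject onto some pair of factors. Its image there is then the graph of an automorphism of $\mathfrak{sp}_4$, which is inner. Over a finite extension, the two representations therefore differ by a character. That character is quadratic, because the similitude characters agree. This contradicts Theorem \ref{thm:quintic}. By Ribet's lemma \cite{Ribet}, the subalgebra is all of $\mathfrak{sp}_4^{\,k}$.

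The threefold $\check X_{\psi_i}$ has $b_1=b_5=0$ and $h^{2,0}=0$, so its even cohomology is spanned by algebraic classes. By the K\"unneth formula, the cohomology of the product is semisimple. It remains to show that the invariants of $\mathfrak{sp}_4^{\,k}$ in any tensor product of the groups $H^3(\check X_{\psi_i})$ are algebraic.

By the invariant theory of the symplectic group, these invariants are spanned by products of the symplectic forms in $H^3(\check X_{\psi_i})\otimes H^3(\check X_{\psi_j})$, for pairs with $\psi_i^5=\psi_j^5$. Up to a scalar, such a form is the $(3,3)$ K\"unneth component of the correspondence induced by $X_{\psi_i} \simeq X_{\psi_j}$. The other components of that correspondence lie in products of even cohomology groups, so they are algebraic. Hence the $(3,3)$ component is algebraic too.
\end{proof}

\begin{exm}
For the mirror of the intersection of two cubics in $\PP^5$, the instanton numbers $1053$ and $52812$ \cite{LT} give the Yukawa coupling $1+117Q+47061Q^2+\cdots$ in the usual coordinate. Since
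\[ 47061/117^2 \neq 975375/575^2, \]
no identity \eqref{eqn:sameyukawa} relates this pencil to the Dwork pencil. So there is a finite set of primes with the following property. A mirror quintic and a mirror bicubic that are both maximally degenerate at one place outside this set have different $L$-functions over every number field.
\end{exm}

Finally, the degenerate place cannot be omitted from Proposition \ref{prop:big}. Candelas--de la Ossa--Elmi--van Straten \cite{CEvS} found a pencil with nonconstant Yukawa coupling whose Euler factors split at the parameters $-1/7$ and $33\pm8\sqrt{17}$. In agreement with our results, none of these numbers reduces to $0$ at any place.

\end{document}
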